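\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ord}{\operatorname{Ord}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bJ}{\mathbf J}

\title[Tangent maps and singular sets of harmonic maps to buildings]{Uniqueness of tangent maps and smoothness of the singular set for harmonic maps to Euclidean buildings}
\author{Claude}
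\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a harmonic map from a Riemannian $n$-manifold into an arbitrary Euclidean building has a unique tangent map outside a set of Hausdorff dimension at most $n-3$. The rest of the singular set lies in countably many $C^{1,\alpha}$ submanifolds of codimension two. For locally finite buildings we show that the singular set is covered, up to an $\cH^{n-2}$-null set, by countably many $C^\infty$ submanifolds of codimension two.
\end{abstract}

\section{Introduction}

Harmonic maps into Euclidean buildings were introduced by Gromov and Schoen \cite{GS} in their work on $p$-adic superrigidity. They have since become a standard tool for studying lattices and fundamental groups of algebraic varieties. These applications depend on a regularity theorem. Call a point \emph{regular} for $u$ if some neighborhood of it is mapped into one apartment. The set $\cS(u)$ of the remaining points has Hausdorff codimension at least two. This is due to \cite{GS} for locally finite buildings, to Sun \cite{Sun} for $\R$-trees, and to Breiner, Dees and Mese \cite{BDM} in general. For locally finite targets, Dees \cite{Dees} showed that $\cS(u)$ is rectifiable, and Breiner and Dees \cite{BD25} showed that each of its strata is rectifiable, using the methods of \cite{NV}. See also \cite{Alp,SS}.

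These results leave two questions open. Does $u$ have a single asymptotic profile at a singular point? How smooth is the singular set? We answer the first outside a set of codimension three, and the second almost everywhere. Throughout, $\Omega$ is a connected smooth Riemannian manifold of dimension $n\ge3$, and $u$ is nonconstant.

\begin{theorem}\label{thm:A}
Let $u:\Omega\to X$ be a harmonic map into a Euclidean building of type $W$, not necessarily locally finite. There is a set $\mathcal E\subset\cS(u)$ with $\dim_{\cH}\mathcal E\le n-3$ such that:
\begin{enumerate}
\item At each $x\in\Omega\setminus\mathcal E$, the map $u$ has a unique tangent map, which is attained at a power rate. Moreover $e^{2\pi i\Ord_u(x)}$ is an eigenvalue of an element of $W$.
\item Near each $x\in\cS(u)\setminus\mathcal E$, we have $u=(h,v)$, where $h$ maps into some $\R^j$, $j\ge0$, and $v$ maps into a building. Here $\Ord_v(x)>1$, and $v$ has a unique tangent map at $x$, which depends on only two variables.
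\item $\cS(u)\setminus\mathcal E$ is contained in countably many $(n-2)$-dimensional submanifolds, each of class $C^{1,\alpha}$ for some $\alpha>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:B}
If $X$ is locally finite, then $\cS(u)$ is contained in the union of an $\cH^{n-2}$-null set and countably many $(n-2)$-dimensional $C^\infty$ submanifolds.
\end{theorem}

\begin{remark}
The bound $n-3$ in Theorem \ref{thm:A} is sharp. Map the eight components of $\{x_1x_2x_3\neq0\}$ to the legs of an $8$-pod, at distance $|x_1x_2x_3|$ from the vertex. This map is harmonic, since folding the pod onto a line turns it into a harmonic function of the same energy. Conclusion (2) fails on $\{0\}\times\R^{n-3}$. We do not know whether tangent maps are unique at the points of $\mathcal E$, or whether Theorem \ref{thm:B} holds without local finiteness.
\end{remark}

For trees, Ognibene and Velichkov \cite{OV} proved uniqueness of the tangent map and $C^{1,\alpha}$ regularity of the singular set at points of order $3/2$. For domains of dimension two, Breiner and Dees \cite{BD26} proved that the order lies in $|W|^{-1}\mathbb Z$. The closest general results concern multi-valued functions on Euclidean domains. Krummel and Wickramasekera \cite{KW}, building on Simon \cite{Sim}, proved that Dirichlet minimizers have unique blow-ups at $\cH^{n-2}$-almost every branch point. Stanbury \cite{Sta} transferred this to multi-valued $C^1$ harmonic functions. Krummel \cite{Kru} showed that two-valued branch sets are analytic where the frequency is constant. In Theorem \ref{thm:A} the exceptional set is smaller by a full dimension than in \cite{KW,Sta}, and Theorem \ref{thm:B} assumes nothing about the order.

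For Theorem \ref{thm:A} we use the frequency of the differential $du$, as Simon and Wickramasekera did for two-valued functions \cite{SW}. Along a circle, $du$ is a section of a flat bundle with holonomy in $W$, so the angular derivative has its spectrum in a fixed discrete set $\Lambda$. We deduce that if the frequency varies by at most $\eta$ near $n-1$ independent points, then it lies within $C\eta$ of $\Lambda$. Because this bound is linear in $\eta$, it can replace an epiperimetric inequality. A covering argument in the style of Cheeger and Naber \cite{CN} then gives decay outside a set of dimension $n-3$.

For Theorem \ref{thm:B} we expand $u$ to arbitrary order, as Figalli and Serra \cite{FS} and Franceschini and Zato\'n \cite{FZ} did for the obstacle problem. The new difficulty is that a tangent map can lie in a wall. The ``linearized'' equation is then nonlinear, since its solutions are harmonic maps into a smaller building. We therefore build the expansion one level at a time. Sorting sheets by the rate at which they separate is an idea also present in \cite{KW}.

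\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} collects known facts and justifies integration by parts across $\cS(u)$.
\item Section \ref{sec:results} states two local theorems and derives Theorems \ref{thm:A} and \ref{thm:B} from them.
\item Section \ref{sec:quant} proves the quantization estimate, and Section \ref{sec:proofA} proves the first local theorem.
\item Sections \ref{sec:models} and \ref{sec:approx} introduce the models and the blow-ups relative to them. Section \ref{sec:proofB} proves the second local theorem.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Euclidean buildings}
We follow \cite{KL}. A Euclidean building $X$ of dimension $N$ and type $W$ is a complete CAT(0) space covered by \emph{charts}. These are isometric embeddings $\iota:\R^N\to X$ whose transition maps are restrictions of isometries with linear part in the finite reflection group $W$. Their images are the \emph{apartments}. The mirrors of $W$ are the \emph{walls}, and they cut $\R^N$ into relatively open \emph{facets}. A \emph{root} is a unit linear form vanishing on a wall. Set
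\[
\Lambda=\{\lambda\in\R: e^{2\pi i\lambda}\text{ is an eigenvalue of an element of }W\},
\]
so that $\mathbb Z\subset\Lambda\subset|W|^{-1}\mathbb Z$.

The \emph{parallel set} of a $j$-flat is a closed convex subset $\R^j\times Y$ of $X$. Here $Y$ is a building of dimension $N-j$ whose Weyl group is a subgroup of $W$, and the product of $\R^j$ with an apartment of $Y$ is an apartment of $X$ \cite[\S4.8]{KL}. We write $\log_p:X\to T_pX$ for the $1$-Lipschitz map to the tangent cone.

We call $X$ \emph{conical} if it is the cone, with vertex $0$, over a finite spherical building. We then write $|q|=d(q,0)$ and use only charts with $\iota(0)=0$. We call $X$ \emph{locally finite} if it is locally isometric to conical buildings.

\subsection{Harmonic maps}
Harmonic means locally energy minimizing \cite{GS,KS}, and $\Ord_u(x)\geq1$ is the order of \cite{GS}.

\begin{theorem}[{\cite[\S6]{GS}, \cite[Theorem 1.1 and \S6]{BDM}}]\label{thm:split}
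The set $\cS(u)$ is closed and $\dim_\cH\cS(u)\le n-2$. If $\Ord_u(x)=1$, then a neighborhood of $x$ is mapped into a parallel set $\R^j\times Y$ with $j\ge1$.
\end{theorem}

Our statements are local. So we take $\Omega$ to be a ball in $\R^n$, with a smooth metric $g$ whose eigenvalues lie in $[0.9,1.1]$. Centers lie in a fixed compact set, radii are small, and constants may depend on $u$ and $g$. Balls are coordinate balls unless stated otherwise. The Lipschitz estimate \cite[Theorem 2.4.6]{KS} and the monotonicity of the order \cite[\S\S2--3]{GS}, \cite[\S2]{BDM} give
\begin{gather}
\sup_{B_r(x)}|\nabla u|^2\le C\fint_{B_{2r}(x)}|\nabla u|^2\le C'\fint_{B_r(x)}|\nabla u|^2\le \frac{C''}{r^{2}}\sup_{B_r(x)}d^2(u,u(x)),\label{eq:doubling}\\
\fint_{B_r(x)}|\nabla u|^2=r^{2\Ord_u(x)-2+o(1)}\quad\text{as }r\to0.\label{eq:order}
\end{gather}
The distance between two harmonic maps is subharmonic.

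\subsection{Tangent maps}
A tangent map at $x$ is an ultralimit of the maps $u(x+r_i\,\cdot)$, where $r_i\to0$ and the distance on $X$ is suitably rescaled. It is harmonic, nonconstant, and homogeneous of degree $\kappa=\Ord_u(x)$ \cite[\S2]{BDM}. The geodesics issuing from $p=u(x)$ embed $T_pX$ isometrically in each such ultralimit of $X$. We say that $u$ has a \emph{unique tangent map} $u_x:\R^n\to T_pX$ if every tangent map equals $u_x$ under this embedding, up to normalization. It is \emph{attained at a power rate} if, for some $\alpha>0$,
\begin{equation}\label{eq:rate}
\sup_{|\xi|\le1}d\big(r^{-\kappa}\log_pu(x+r\xi),u_x(\xi)\big)\le Cr^\alpha .
\end{equation}

\subsection{The differential}
Near a regular point write $u=\iota\circ\hat u$ and $f_i=\partial_i\hat u\in\R^N$. A change of chart acts on $f=(f_1,\dots,f_n)$ by an element of $W$. So inner products of the $f_i$ and their derivatives are defined on the regular set, hence almost everywhere. Along a curve in the regular set we may choose successive charts so that $f$ is smooth. Along a closed curve, $f$ then returns multiplied by an element of $W$.

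\begin{lemma}\label{lem:ibp}
The function $e=|\nabla u|^2$ is continuous, $\langle f_i,f_j\rangle\in W^{1,2}_{loc}$, and
\begin{equation}\label{eq:cacc}
\int_{B_r(x)}|\partial f|^2\le Cr^{-2}\int_{B_{2r}(x)}|f|^2 .
\end{equation}
For $\varphi\in C^1_c(\Omega)$,
\begin{equation}\label{eq:null}
\int\varphi\big(\langle\partial_kf_i,\partial_lf_j\rangle-\langle\partial_lf_i,\partial_kf_j\rangle\big)=\int\partial_l\varphi\,\langle f_i,\partial_kf_j\rangle-\partial_k\varphi\,\langle f_i,\partial_lf_j\rangle .
\end{equation}
\end{lemma}

\begin{proof}
We prove the lemma by induction on $N$, together with the Bochner identity
\begin{equation}\label{eq:bochner}
\int\varphi\big(|\nabla du|^2+\operatorname{Ric}(du,du)\big)\,d\mu_g=-\frac12\int g(\nabla\varphi,\nabla e)\,d\mu_g .
\end{equation}
The set $\cS(u)$ is closed and $\cH^{n-1}$-null. So wherever $\partial f\in L^2$, we have $\langle f_i,f_j\rangle\in W^{1,2}$, and both identities extend to continuous $\varphi\in W^{1,2}$ of compact support.

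Near a point of order one, $u=(h,v)$ by Theorem \ref{thm:split}. Each integrand is the sum of those for $h$ and $v$, so the inductive hypothesis applies. At a point of higher order, $e$ tends to $0$ by \eqref{eq:doubling} and \eqref{eq:order}. Thus $e$ is continuous, and the two identities hold in the open set $\{e>0\}$.

Let $\psi_\epsilon=\psi(e/\epsilon)$, where $\psi$ increases from $0$ to $1$ on $[1,2]$. Take $\varphi=\eta^2\psi_\epsilon$ in \eqref{eq:bochner}, with $\eta$ a cutoff function. The term containing $\psi'$ has a favorable sign, and $|\nabla e|\le2|du||\nabla du|$. Letting $\epsilon\to0$ gives \eqref{eq:cacc}, since $\partial f=0$ almost everywhere on $\{e=0\}$. Now use $\varphi\psi_\epsilon$ in either identity. The terms containing $\psi'$ are bounded by $C\int_{\{0<e<2\epsilon\}\cap\operatorname{spt}\varphi}(|\partial f|^2+|f|^2)$, which tends to $0$.
\end{proof}

\section{Local and Global Results}\label{sec:results}

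\subsection{Local results}

\begin{theorem}\label{thm:locA}
The set $\{\Ord_u>1\}$ is the union of a set of dimension at most $n-3$ and countably many Borel sets $G$ of the following kind. There are $\kappa\in\Lambda$, $\alpha\in(0,\frac12]$ and $C$ such that:
\begin{enumerate}
\item Every $x\in G$ has order $\kappa$ and a unique tangent map $u_x$. Both \eqref{eq:rate} and $d(u(x'),u(x))\le C|x'-x|^\kappa$ hold.
\item The map $u_x$ is invariant under an $(n-2)$-plane $V_x$.
\item The set $G$ lies in a $C^{1,\alpha}$ submanifold that is tangent to $V_x$ at each $x\in G$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:locB}
Let $X$ be conical and let $G$ be as in Theorem \ref{thm:locA}. Then $G\cap u^{-1}(0)$ is covered, up to an $\cH^{n-2}$-null set, by countably many $(n-2)$-dimensional $C^\infty$ submanifolds.
\end{theorem}

\subsection{Proofs of the global results}

\begin{proof}[Proof of Theorem \ref{thm:A}]
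At a regular point, the tangent map is the leading Taylor polynomial of $\hat u$, and (1) holds. At points of order greater than one, apply Theorem \ref{thm:locA}. The points of order one are covered by countably many balls on which $u=(h,v)$, with $v$ mapping into a building of lower dimension. In such a ball $\cS(u)\subset\cS(v)$, and we apply induction on $N$ to $v$. If both $h$ and $v$ satisfy (1) at $x$, then so does $u$: the order of $u$ is the smaller of the two orders, and a factor of larger order contributes $O(r^\alpha)$ to \eqref{eq:rate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We may assume that $X$ is conical. Suppose that $\Ord_u(x)=1$ or $u(x)\ne0$. Then near $x$ we have $u=(h,v)$, where $v$ maps into a conical building of lower dimension. In the second case this is because $X$ splits off a line near $u(x)$. Induction on $N$ applies near these points. Theorems \ref{thm:locA} and \ref{thm:locB} handle the others.
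\end{proof}

\section{Quantization of the Frequency}\label{sec:quant}

Let $S_x=g(x)^{-1/2}$ and $f^{x,r}(\xi)=S_xf(x+rS_x\xi)$. When $x$ and $r$ are fixed we write $f$ for $f^{x,r}$. Let $\phi(\xi)=(1-|\xi|^2)_+^2$, $R=\xi\cdot\nabla$, and $T_{ij}=\xi_i\partial_j-\xi_j\partial_i$. Since $\partial_if_j=\partial_jf_i$,
\begin{equation}\label{eq:R}
Rf=\mathcal Af+\xi\dv f,\qquad\text{where }(\mathcal Af)_j=\sum_iT_{ij}f_i .
\end{equation}
Define
\[
H(x,r)=\int|f|^2\phi,\qquad D(x,r)=\int\langle f,\mathcal Af\rangle\phi .
\]
The harmonic map equation gives $|\dv f|\le Cr(|f|+|\partial f|)$. Hence \eqref{eq:doubling} and \eqref{eq:cacc} give
\begin{equation}\label{eq:err}
\int_{B_1}|f|^2+|\partial f|^2\le CH,\qquad\int_{B_1}|\dv f|^2\le Cr^2H .
\end{equation}

\begin{lemma}\label{lem:mono}
For a suitable constant $C_0$, the \emph{frequency} $\Theta=D/H+C_0r$ satisfies
\[
r\partial_r\Theta\ge r+\frac1H\int|Rf-\Theta f|^2\phi,\qquad r\partial_r\log H=2\Theta+O(r).
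\]
In particular $\Theta(x,r)$ decreases to $\Ord_u(x)-1$ as $r\to0$.
\end{lemma}

\begin{proof}
By scaling, $r\partial_rH=2\int\langle f,Rf\rangle\phi=2D+O(r)H$ and
\[
r\partial_rD=-\int\langle f,\mathcal Af\rangle\dv(\phi\,\xi).
\]
The fields $R$ and $T_{ij}$ commute, and $\phi T_{ij}$ is divergence free. So \eqref{eq:null} gives
\[
r\partial_rD=\sum_{i,j}\int\big(\langle Rf_j,T_{ij}f_i\rangle-\langle T_{ij}f_j,Rf_i\rangle\big)\phi=2\int\langle Rf,\mathcal Af\rangle\phi .
\]
By \eqref{eq:R} and \eqref{eq:err}, this equals $2\int|Rf|^2\phi+O(r)H$. Therefore
\[
r\partial_r(D/H)=\frac2H\int|Rf-(D/H)f|^2\phi+O(r),
\]
and it suffices to take $C_0$ large. The last assertion follows from \eqref{eq:order}.
\end{proof}

\begin{lemma}\label{lem:circles}
Let $V\subset\R^n$ be an $(n-2)$-plane, let $a\ge a_0>0$, and let $\nu$ be a point of $\Lambda$ nearest to $a$. Put $\mathcal G=|Rf-af|+|\nabla_Vf|+|\dv f|$. Then
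\[
|D-\nu H|\le C(n,W,a_0)\int\mathcal G^2\phi .
\]
\end{lemma}

\begin{proof}
Rotate so that $\xi=(z,y)$, with $z=\xi_1+i\xi_2=\rho e^{i\theta}$ and $V=\{z=0\}$. All pointwise estimates are on $B_1$. For $j>2$ we have $\partial_if_j=\partial_jf_i$. Thus $|\nabla f_j|\le\mathcal G$, and so $a|f_j|\le2\mathcal G$. Also $|\partial_1f_1+\partial_2f_2|\le C\mathcal G$.

Let $F=f_1-if_2\in\C^N$. Then $(\partial_1+i\partial_2)F=\partial_1f_1+\partial_2f_2$, while $\bar z(\partial_1+i\partial_2)=\rho\partial_\rho+i\partial_\theta$. Since $\rho\partial_\rho F=aF+O(\mathcal G)$, we obtain
\begin{equation}\label{eq:theta}
|{-i}\partial_\theta F-aF|\le C\mathcal G .
\end{equation}

Next split $D=\sum_{i,j}\int\langle f_j,T_{ij}f_i\rangle\phi$ into three parts. The terms with $i,j\le2$ give $\int\re\langle-i\partial_\theta F,F\rangle\phi$. By \eqref{eq:R}, the terms with $j>2$ give $\sum_{j>2}\int\langle f_j,Rf_j-\xi_j\dv f\rangle\phi$. After an integration by parts, the terms with $j\le2<i$ give
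\[
\sum_{i>2}\int\big\langle f_i,\ \xi_1\partial_if_1+\xi_2\partial_if_2-\xi_i(\partial_1f_1+\partial_2f_2)\big\rangle\phi .
\]
The last two parts, and $\nu\sum_{j>2}\int|f_j|^2\phi$, are bounded by $C\int\mathcal G^2\phi$. Hence
\begin{equation}\label{eq:DnuH}
D-\nu H=\int\re\langle-i\partial_\theta F-\nu F,F\rangle\phi+O\Big(\int\mathcal G^2\phi\Big).
\end{equation}

The map $(z,y)\mapsto(\rho,y)$ sends the singular set to a null subset of $\R^{n-1}$. So almost every circle on which $\rho$ and $y$ are constant lies in the regular set. On such a circle $F(\theta+2\pi)=wF(\theta)$ for some $w\in W$. Diagonalizing $w$ gives an orthogonal expansion $F=\sum_{\lambda\in\Lambda}F_\lambda e^{i\lambda\theta}$. For $\lambda\in\Lambda\setminus\{\nu\}$ we have $|W|^{-1}\le|\lambda-\nu|\le2|\lambda-a|$. Therefore
\[
\Big|\sum_\lambda(\lambda-\nu)|F_\lambda|^2\Big|\le4|W|\sum_\lambda(\lambda-a)^2|F_\lambda|^2 .
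\]
Since $\phi$ is constant on each circle, the lemma follows from \eqref{eq:theta} and \eqref{eq:DnuH}.
\end{proof}

Points $x_0,\dots,x_{n-2}$ are \emph{$s$-independent} if each $x_i$, $i\geq1$, has distance at least $s$ from the affine span of its predecessors.

\begin{proposition}\label{prop:quant}
Let $x_0,\dots,x_{n-2}$ be $\rho r$-independent points of a ball of radius $r$. Let $a\ge a_0>0$ and $\eta\le1$. Suppose that $\Theta(x_i,s)\in[a,a+\eta]$ for all $i$ and all $s\in[r,16r]$. Then
\[
\dist(a,\Lambda)\le C(\rho,a_0)\,\eta .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:mono}, $r\le\eta$. For each $i$ the same lemma gives $s\in[8r,16r]$ such that $\int|Rf^{x_i,s}-\Theta f^{x_i,s}|^2\phi\le2\eta H(x_i,s)$. In the original coordinates $R$ is the field $(x-x_i)\cdot\nabla$. Put $f=f^{x_0,r}$ and $\xi^i=S_{x_0}^{-1}(x_i-x_0)/r$. By \eqref{eq:doubling},
\[
\int_{B_1}|(\xi-\xi^i)\cdot\nabla f-af|^2\le C\eta H(x_0,r).
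\]
Subtracting the case $i=0$ gives $\int_{B_1}|\nabla_Vf|^2\le C(\rho)\eta H$, where $V$ is the span of the $\xi^i$. Lemma \ref{lem:circles} and \eqref{eq:err} now give $\dist(D/H,\Lambda)\le C\eta$. Finally $|D/H-a|\le\eta+C_0r$.
\end{proof}

\section{Proof of Theorem \ref{thm:locA}}\label{sec:proofA}

\subsection{Decay of the frequency}
Let $\nu<\nu^+$ be consecutive points of $\Lambda$, and let $\tau,r_0\in(0,1)$ be small. The set $\{\Ord_u>1\}$ is covered by countably many sets of the form
\[
Z=\{x:\ \Theta(x,0^+)\ge\max(\nu,\tau),\ \ \Theta(x,r_0)\le\nu^+-\tau\}.
\]
For $x\in Z$ and $r\le r_0$, put $\omega(x,r)=\Theta(x,r)-\nu\in(0,1]$.

\begin{proposition}\label{prop:cover}
For each $\epsilon\in(0,1)$ there are $\alpha>0$ and $C$ such that $\{x\in Z:\omega(x,r)\ge r^\alpha\}$ is covered by $Cr^{3-n-\epsilon}$ balls of radius $r$, for all $r\le r_0$.
\end{proposition}

\begin{proof}
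We choose small constants $\rho\le1/16$, $\eta$ and $\alpha$, in this order. It suffices to consider $r=r_m:=\rho^mr_0$ with $m$ large. Give $x$ the labels
\[
\ell_j(x)=\lfloor-\eta^{-1}\log\omega(x,r_j)\rfloor,\qquad 0\le j\le m .
\]
They form a nondecreasing sequence of nonnegative integers. If $\omega(x,r_m)\ge r_m^\alpha$ and $\alpha$ is small, then $\ell_m\le\epsilon m/6$. There are at most $2\cdot4^m$ such sequences. Fix one, and let $Z'$ be the set of points with these labels.

Suppose that $\ell_{j-1}=\ell_j$, and put $a=\nu+e^{-\eta(\ell_j+1)}$. For $x\in Z'$ and $s\in[r_j,r_{j-1}]$ we have
\[
a\le\Theta(x,s)\le a+(e^\eta-1)(a-\nu).
\]
Also $a\ge\tau/2$ for small $\eta$, and $\dist(a,\Lambda)\ge\tau(a-\nu)$. Suppose that a ball of radius $r_j$ contained $n-1$ points of $Z'$ that are $\rho r_j$-independent. Proposition \ref{prop:quant} would give $\tau\le C(\rho,\tau)(e^\eta-1)$, which is false for small $\eta$. So in each such ball, $Z'$ lies within $\rho r_j$ of an $(n-3)$-plane. It is then covered by $c(n)\rho^{3-n}$ balls of radius $r_{j+1}$.

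There are at most $\epsilon m/6$ other values of $j$, and for these we use $c(n)\rho^{-n}$ balls. In total we need $C(4c(n))^m\rho^{(3-n-\epsilon/2)m}$ balls. Now choose $\rho$ so that $4c(n)\le\rho^{-\epsilon/2}$.
\end{proof}

By Proposition \ref{prop:cover}, the points of $Z$ with $\omega(x,2^{-j})\ge2^{-j\alpha}$ for infinitely many $j$ form a set of dimension at most $n-3+\epsilon$. Let $\epsilon\to0$. Outside a set of dimension $n-3$, the set $\{\Ord_u>1\}$ is then covered by countably many compact sets $G$ on which
\[
|\Theta(x,r)-\beta|\le Cr^\alpha\qquad(r\le r_0).
\]
Here $\beta\in\Lambda$ is positive, $\alpha\le\frac12$, and the constants depend only on $G$. The order on $G$ is $\kappa=\beta+1$. We return to the original coordinates. By Lemma \ref{lem:mono} and \eqref{eq:doubling}, for $x\in G$,
\begin{gather}
C^{-1}r^{2\beta}\le\fint_{B_r(x)}|f|^2\le\sup_{B_r(x)}|f|^2\le Cr^{2\beta},\label{eq:size}\\
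\fint_{B_r(x)}|(x'-x)\cdot\nabla f-\beta f|^2\,dx'\le Cr^{2\beta+\alpha}.\label{eq:almosthom}
\end{gather}

\subsection{Uniqueness of the tangent map}
Fix $x\in G$ and let $p=u(x)$. For almost every $\xi\in B_1$, the points $x+t\xi$ with $0<t\le r$ are regular. The curve $c(s)=u(x+s^{1/\kappa}\xi)$ then lies locally in apartments. Its velocity there is $\kappa^{-1}t^{-\beta}\xi\cdot f(x+t\xi)$, where $s=t^\kappa$. Hence
\[
\int_0^{r^\kappa}|c''|\,ds\le\epsilon(\xi,r):=\int_0^rt^{-\beta-1}\,|t\xi\cdot\nabla f-\beta f|(x+t\xi)\,dt .
\]
By \eqref{eq:almosthom}, $\int_{B_1}\epsilon(\xi,r)\,d\xi\le Cr^{\alpha/2}$.

Let $\gamma:[0,r^\kappa]\to X$ be the geodesic from $p$ to $c(r^\kappa)$. The midpoint of $c(s-h)$ and $c(s+h)$ is at distance $\frac12h^2|c''(s)|+o(h^2)$ from $c(s)$. By convexity of the distance in $X$, it follows that $d(c,\gamma)''\ge-|c''|$. Since $d(c,\gamma)$ vanishes at both ends,
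\begin{equation}\label{eq:geod}
d(c(s),\gamma(s))\le s\,\epsilon(\xi,r).
\end{equation}

Put $u_r(\xi)=r^{-\kappa}\log_pu(x+r\xi)$. Then $s^{-1}\log_p\gamma(s)=u_r(\xi)$. So \eqref{eq:geod} gives $d(u_t(\xi),u_r(\xi))\le\epsilon(\xi,r)$ for $t<r$. The maps $u_r$ are uniformly Lipschitz by \eqref{eq:size}. They therefore converge uniformly to a map $u_x$, and \eqref{eq:rate} holds with exponent $\alpha/(2n+2)$.

Consider any ultralimit of the maps $u(x+r_i\,\cdot)$ into $(X,r_i^{-\kappa}d)$. By \eqref{eq:geod}, its value at $\xi$ lies within $\epsilon(\xi,r)$ of the image of $u_r(\xi)$, for every $r$. So it equals $u_x$, and it is nonconstant by \eqref{eq:doubling} and \eqref{eq:size}. This proves (1).

\subsection{The tangent planes}
Define quadratic forms on $\R^n$ by
\[
q_{x,r}(\tau)=r^{-2\beta}\fint_{B_r(x)}|\tau\cdot f|^2 .
\]
By \eqref{eq:almosthom}, $|r\partial_r\sqrt{q_{x,r}(\tau)}|\le Cr^{\alpha/2}|\tau|$. Thus $\sqrt{q_{x,r}}$ converges at rate $r^{\alpha/2}$ to a limit $\sqrt{q_x}$, and $q_x$ is continuous in $x\in G$. The map $u_x$ is invariant under $V_x=\ker q_x$. We have $\dim V_x\le n-2$, since a nonconstant harmonic map of one variable is a geodesic and has order one.

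Let $x,x_1\in G$, $r=|x_1-x|$ and $\tau=(x_1-x)/r$. Subtracting \eqref{eq:almosthom} at the two points gives $\fint_{B_r(x)}r^2|\partial_\tau f|^2\le Cr^{2\beta+\alpha}$. By the symmetry of $\partial_if_j$,
\[
(x'-x)\cdot\nabla(\tau\cdot f)=(x'-x)\cdot\partial_\tau f .
\]
So a second use of \eqref{eq:almosthom} gives $q_{x,r}(\tau)\le Cr^\alpha$, whence $q_x(\tau)\le Cr^\alpha$. For a unit vector $\tau'\in V_x$ we have $q_{x_1,r}(\tau')\le Cq_{x,2r}(\tau')\le Cr^\alpha$, whence $q_{x_1}(\tau')\le Cr^\alpha$.

Divide $G$ into countably many Borel sets on which $\dim V_x$ is constant and the positive eigenvalues of $q_x$ are bounded below. On each of them,
\[
\dist(x_1-x,V_x)\le Cr^{1+\alpha/2},\qquad\dist(V_x,V_{x_1})\le Cr^{\alpha/2}.
\]
By Whitney's extension theorem \cite{Whi}, each set lies locally in a $C^{1,\alpha/2}$ submanifold tangent to the planes $V_x$. We add the sets with $\dim V_x\le n-3$ to the exceptional set, and decrease $\alpha$. This proves Theorem \ref{thm:locA}.\qed

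\section{Models and Harmonic Sections}\label{sec:models}

From now on $X$ is conical. In this section $\R^n=\C\times\R^{n-2}$ is Euclidean, with coordinates $(z,y)$. We write $\theta=\arg z$ and $V=\{z=0\}$.

\subsection{Models}
A model describes a map $\sum_jb_j\re(a_jz^{\kappa_j})$ with $b_1\gg b_2\gg\cdots$, in which each term moves off walls that contain all the earlier terms.

\begin{definition}
A \emph{model} $M$ of depth $m$ consists of the following data.
\begin{enumerate}
\item An element $w\in W$ and $w$-invariant subspaces $0=L_0\subsetneq L_1\subsetneq\dots\subsetneq L_m=L$. Each $L_j$ with $j\ge1$ is $\R^N$ or an intersection of walls. We put $E_j=L_j\cap L_{j-1}^\perp$. A root has \emph{level} $j$ if it vanishes on $L_{j-1}$ but not on $L_j$.
\item Numbers $1<\kappa_1\le\dots\le\kappa_m$, and nonzero vectors $a_j^0\in E_j\otimes\C$ with $wa_j^0=e^{2\pi i\kappa_j}a_j^0$.
\item Increasing angles $\theta_l$, $l\in\mathbb Z$, with $\theta_{l+q}=\theta_l+2\pi$ for some $q$. We require $\re(\chi(a_j^0)e^{i\kappa_j\theta_l})\ne0$ for every root $\chi$ of level $j$. The signs of these numbers determine a facet $\tau_l$ that is open in $L$.
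\item Charts $\iota_l$ with $\iota_{l-1}=\iota_l$ on $\tau_l$ and $\iota_{l+q}\circ w=\iota_l$.
\end{enumerate}
\end{definition}

Let $\Pi_l=L\times Y_l$ be the parallel set of $\iota_l(L)$. We shall use the following fact:
\begin{equation}\label{eq:star}
\begin{gathered}
\text{if $c\in L$ and $|\chi(c)|>\rho$ for all roots $\chi$ not vanishing on $L$,}\\
\text{then $B_\rho(\iota_lc)\subset\Pi_l$.}
\end{gathered}
\end{equation}
To see this, let $\tau$ be the facet of $c$. Any point of the ball lies in a closed chamber having $\iota_l(\tau)$ as a face. That chamber lies in an apartment together with $\iota_l(-\tau)$, and this apartment contains $\iota_l(L)$.

By \eqref{eq:star}, the sets $\Pi_{l-1}$ and $\Pi_l$ coincide near $\iota_l(\tau_l)$. This identifies the cones $Y_{l-1}$ and $Y_l$. We obtain a flat bundle $\mathcal Y$ over $\R^n\setminus V$, with fiber $Y_l$ over $\theta_l\le\theta\le\theta_{l+1}$. Let $\mathcal V$ be the flat bundle with fiber $L$ and monodromy $w$. A section of $\mathcal V\times\mathcal Y$ is \emph{harmonic} if it is locally a harmonic map into some $\Pi_l$. A \emph{cylinder} is a homogeneous harmonic section that does not depend on $y$.

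\begin{lemma}\label{lem:extend}
Let $\psi$ be a nonzero cylinder in $\mathcal Y$ of degree $\sigma\ge\kappa_m$. There is a model $M^+$ of depth $m+1$, with $\kappa_{m+1}=\sigma$, with the same $L_j$ and $\kappa_j$ for $j\le m$, and with charts that extend the maps $\iota_l|_L$. In these charts $\psi=\re(a_{m+1}^0z^\sigma)$. Likewise, each tangent map $u_x$ in Theorem \ref{thm:locA} with $u(x)=0$ defines a model of depth one.
\end{lemma}

\begin{proof}
The singular set of $\psi$ is invariant under dilations and under $V$, so it is empty by Theorem \ref{thm:split}. Refine the angles $\theta_l$, and move them slightly, so that on each closed sector $\psi$ lies in the interior of a sector mapped into one apartment of $Y_l$. The product of this apartment with $L$ has a chart extending $\iota_l|_L$. Compose these charts successively with elements of $W$ fixing $L$, so that the coordinates of $\psi$ agree on overlaps. Then $\psi=\re(az^\sigma)$ in all of them, for a single $a\in L^\perp\otimes\C$.

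After a full turn the coordinates change by some $w'\in W$, with $w'=w$ on $L$ and $w'a=e^{2\pi i\sigma}a$. Let $L_{m+1}$ be the intersection of the walls containing $L$, $\re a$ and $\operatorname{Im}a$. Condition (3) holds for generic angles. Consecutive charts agree at a point of the new facet $\tau_l$, hence on all of it. For the last assertion take $L=0$ and $Y_l=X$.
\end{proof}

The same argument shows that every nonzero cylinder $\psi$ of degree $\sigma$ has coordinates $\hat\psi=\re(az^\sigma)$ that are single-valued on a finite cover of $\R^n\setminus V$.

\subsection{Harmonic sections}
Let $\|\bJ\|_{\xi,t}$ denote the root mean square of $|\bJ|$ on $B_t(\xi)$.

\begin{lemma}\label{lem:sections}
Consider bounded harmonic sections of $\mathcal V\times\mathcal Y$ on a ball with $V$ removed.
\begin{enumerate}
\item The distance between two sections extends subharmonically across $V$. A bounded sequence of sections subconverges in $L^2_{loc}$, and locally uniformly off $V$.
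\item At each $\xi\in V$, Almgren's monotonicity formula holds for $\int_{\partial B_t(\xi)}|\bJ|^2$. Hence $\log\|\bJ\|_{\xi,t}$ is convex in $\log t$, and it is affine only if $\bJ$ is homogeneous about $\xi$. Its limiting slope as $t\to0$ is denoted $\ord_\xi\bJ$, with $\ord_\xi 0=\infty$.
\item Let $\bJ$ be defined on $\R^n\setminus V$ and bounded on bounded sets. If $\|\bJ\|_{0,t}\le Ct^\sigma$ for large $t$, and $\ord_\xi\bJ\ge\sigma$ for all $\xi\in V$, then $\bJ$ is a cylinder of degree $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $V$ has zero capacity, harmonic maps are locally Lipschitz, and the fibers are locally compact.

For (2), note that $\Delta|\bJ|^2=2|\nabla\bJ|^2$ and that the stress-energy tensor is divergence free off $V$. Indeed, both identities hold on the regular set, and the singular set is $\cH^{n-1}$-null. The first identity extends across $V$ because $|\bJ|^2$ is bounded. In particular the energy is locally finite. Applying (1) to translates of $\bJ$ shows that $|\partial_y\bJ|$ is locally bounded. Now test the stress-energy tensor with a field tangent to $V$, cut off where $|z|\le2\rho$. The error is at most $C(E_\rho+E_\rho^{1/2})$, where $E_\rho$ is the energy of that region, and it tends to $0$. The usual proof of monotonicity \cite[\S2]{GS} therefore applies.

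In (3), convexity makes $\bJ$ homogeneous of degree $\sigma$ about each point of $V$. Composing two dilations with different centers shows that $\bJ$ is invariant under $V$.
\end{proof}

\begin{lemma}[Gap]\label{lem:gap}
For each $\sigma\ge0$ there is $\eta_\sigma>0$ with the following property. Let $\bJ\ne0$ be a harmonic section that is homogeneous of degree $s\in[\sigma,\sigma+\eta_\sigma]$ and bounded on bounded sets. If $\ord_\xi\bJ\ge\sigma$ for all $\xi\in V$, then $s=\sigma$ and $\bJ$ is a cylinder.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sections}(3) it suffices to show that $s=\sigma$. If the lemma fails, there is a sequence of such sections with $\|\bJ\|_{0,1}=1$ and $0<\eta:=s-\sigma\to0$. A subsequence converges to a nonzero cylinder $\psi$ of degree $\sigma$. The convergence is uniform on $B_1$, since $d(\bJ,\psi)$ is subharmonic. If $\sigma=0$, then $|\psi|$ is a positive constant while $\bJ$ tends to $0$ at the origin, a contradiction. So let $\sigma>0$, and put $\rho=\eta^{1/\sigma}$.

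At each point of $V$ and at each scale, Almgren's frequency of $\bJ$ lies in $[\sigma,s]$. By the monotonicity formula and Cauchy--Schwarz, the normalized traces of $\bJ$ on concentric spheres of radii $1$ and $t$ differ in $L^2$ by at most $C\sqrt{\eta\log(1/t)}$. This tends to $0$ for $t\ge\rho$, and also $t^\eta\to1$. Hence $t^{-\sigma}\bJ(\xi+t\,\cdot)\to\psi$ locally uniformly off $V$, uniformly over $\xi\in V\cap B_2$ and $t\in[\rho,1]$.

We next extract a harmonic function from $\bJ$. A harmonic map $v$ into $X$, with coordinates $\hat v$, defines a $|W|$-valued function $[v]=\sum_{\gamma\in W}[\![\gamma\hat v]\!]$. This function is $C^1$. Indeed, where $v$ splits as in Section \ref{sec:results}, this follows by induction on $N$. At the remaining points $v=0$ and $|\nabla v|$ tends to $0$. Wherever $[v]$ decomposes into $C^1$ functions, these are harmonic. By \cite[Theorem 1.1]{Sta}, the derivative of such a function is locally Dirichlet minimizing. So by \eqref{eq:cacc} and Almgren's H\"older estimate \cite[Theorem 3.9]{DS}, the derivatives $D[v]$ are locally equicontinuous when $v$ is bounded. Uniform convergence of $v$ therefore implies locally uniform convergence of $D[v]$.

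Distinct sheets $\gamma\hat\psi$ have derivatives at distance at least $c|z|^{\sigma-1}$ from each other. Work on the region $\{|z|\ge\rho|\xi|\}$, lifted to a finite cover where $\hat\psi$ is single-valued. There the sheets of $[\bJ]$ whose derivative is close to $D\hat\psi$ form a separate cluster. Let $F$ be their average. It is locally Lipschitz, and harmonic off a closed $\cH^{n-1}$-null set, so it is harmonic. It is homogeneous of degree $s$ and converges to $\hat\psi$. On the unit sphere, $|F|+|z||\nabla F|\le C|z|^\sigma$.

Apply Green's formula to $F$ and $\hat\psi$ on the part of the unit sphere where $|z|>\rho$:
\[
\big(s(s+n-2)-\sigma(\sigma+n-2)\big)\int\langle F,\hat\psi\rangle=O(\rho^{2\sigma}).
\]
Thus $\eta\le C\eta^2$, a contradiction.
\end{proof}

\section{Approximation by Models}\label{sec:approx}

Let $G$, $\kappa$ and $\alpha$ be as in Theorem \ref{thm:locA}, and replace $G$ by $G\cap u^{-1}(0)$. Fix an integer $k>\kappa+3$ and a model $M$ with $\kappa_1=\kappa$. Constants may now depend on $G$, $k$ and $M$.

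\subsection{Approximate solutions}
We add three more data to $M$. They are a complex linear form $\ell^0$ on $\R^n$ of real rank two, a complex linear functional $e$ with $e(a^0_1)=1$, and a number $\eta_M>0$. We take $\eta_M$ small in terms of the other data and $k$. The smallness required below is locally uniform in those data.

An \emph{ansatz} $P=(\zeta,A_{j\lambda})$ is a collection of polynomials of degree at most $k$ on $\R^n$. The polynomial $\zeta$ is complex-valued. For $1\le j\le m$ and $\lambda\in\Lambda\cap[\kappa_j,\kappa_j+1)$, the polynomial $A_{j\lambda}$ takes values in the $e^{2\pi i\lambda}$-eigenspace of $w$ on $E_j\otimes\C$. We require $e(A_{1\kappa})\equiv1$. Set
\[
\hat v_P=\re\sum_{j,\lambda}\zeta^\lambda A_{j\lambda},\qquad v_P=\iota_l\circ\hat v_P\quad\text{where }\theta_l\le\arg\zeta\le\theta_{l+1}.
\]

For a ball $B=B_r(x)$, define the rescaled data
\[
\zeta^B(\xi)=r^{-1}\zeta(x+r\xi),\qquad A_j^B(\xi)=\big(r^\lambda A_{j\lambda}(x+r\xi)\big)_\lambda .
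\]
Let $\|\cdot\|$ be the supremum norm on $B_1$, and put
\[
|P-P'|_B=r^\kappa\|\zeta^B-\zeta'^B\|+\sum_j\|A_j^B-A_j'^B\| .
\]
We regard a vector such as $a_j^0$ as a constant tuple, placed in the slot $\lambda=\kappa_j$. We call $P$ \emph{admissible} on $B$ if there are amplitudes $b_j$ such that
\[
\|\zeta^B-\ell^0\|\le\eta_M,\qquad\|A_j^B-b_ja_j^0\|\le\eta_Mb_j,\qquad b_1=r^\kappa,\quad0\le b_{j+1}\le\eta_Mb_j .
\]
The admissible set is compact and convex. For admissible $P$ and $\arg\zeta$ near $\theta_l$, we have $\hat v_P\in\overline{\tau_l}$. So $v_P$ is a well defined Lipschitz map on $B$. Away from $\{\zeta=0\}$ it lies locally in one chart.

Define
\begin{align*}
\cQ_0&=\zeta\Delta\zeta+(\kappa-1)\nabla\zeta\cdot\nabla\zeta,\\
\cQ_{j\lambda}&=\zeta\Delta A_{j\lambda}+2\lambda\nabla\zeta\cdot\nabla A_{j\lambda}+\tfrac{\lambda(\kappa-\lambda)}{\kappa-1}A_{j\lambda}\Delta\zeta .
\end{align*}
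A direct computation gives
\begin{equation}\label{eq:lap}
\Delta(\zeta^\lambda A_{j\lambda})=\tfrac{\lambda(\lambda-1)}{\kappa-1}\zeta^{\lambda-2}\cQ_0A_{j\lambda}+\zeta^{\lambda-1}\cQ_{j\lambda}.
\end{equation}
Let $\cQ^B(P)$ be the collection $(r^\kappa\cQ_0,\cQ_{j\lambda})$, computed from the rescaled data and the metric $g(x+r\xi)$. Define the \emph{defect}
\[
\df(P,B)=\sup_Bd(u,v_P)+r^{-\alpha/2}\|\cQ^B(P)\|_{C^k(B_1)}+r^k .
\]
Let $\delta(x,r)=\delta_M(x,r)$ be its minimum over admissible $P$.

We call $x\in G$ \emph{compatible} with $M$ if $u_x$ is given in the charts of $M$ by $\re(a_1\ell_x^\kappa)$, where $\ell_x$ is a linear form with $g(x)(\ell_x,\ell_x)=0$, and
\[
e(a_1)=1,\qquad\|\ell_x-\ell^0\|<\eta_M,\qquad|a_1-a_1^0|<\eta_M .
\]
We use $\delta(x,r)$ only at compatible points. At such a point let $P_x$ be the ansatz with $\zeta=\ell_x(\,\cdot-x)$, $A_{1\kappa}=a_1$, and all other coefficients zero. In blow-ups at $x$ we use the metric $g(x)$, and we write $z=\ell_x$ and $V=V_x$.

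Let $\mathcal L_\mu p=z^{1-\mu}\Delta(z^\mu p)$. After normalizing the amplitude $b_1$ to $1$, the linearizations of $\hat v_P$ and $\cQ$ at $P_x$, in the direction $\dot P=(\dot\zeta,\dot A)$, are
\begin{equation}\label{eq:lin}
\dot v=\re\Big(\kappa z^{\kappa-1}\dot\zeta\,a_1+\sum z^\lambda\dot A_{j\lambda}\Big),\qquad\mathcal L\dot P=\big(\mathcal L_{\kappa-1}\dot\zeta,\ \mathcal L_\lambda\dot A_{j\lambda}\big).
\end{equation}
For $\mu>0$, a polynomial $h(y)$, and a constant $c>0$ depending only on $\ell_x$,
\[
\mathcal L_\mu(z^a\bar z^bh)=c\,b(a+\mu)z^a\bar z^{b-1}h+z^{a+1}\bar z^b\Delta h .
\]
By induction on $\deg h$, the operator $\mathcal L_\mu$ maps the polynomials of degree at most $k$ onto those of degree at most $k-1$. If $\mathcal L_\mu p=0$, then $z^\mu p$ contains only angular frequencies that are at least $\mu$. Indeed, in each frequency the term of lowest order in $|z|$ has $b=0$.

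A bounded harmonic section $F$ of $\mathcal V$ has a Fourier expansion
\[
F=\re\sum_{j}\sum_{\mu\ge0}z^\mu\Phi_{j\mu}(|z|^2,y),
\]
where $\Phi_{j\mu}$ takes values in the $e^{2\pi i\mu}$-eigenspace of $w$ on $E_j\otimes\C$. The \emph{high part} of $F$ consists of the terms with $\mu\ge\kappa_j$, together with the component of $\Phi_{1,\kappa-1}$ along $a_1$. The rest is the \emph{low part}. Both parts are harmonic, and they are orthogonal on every circle around $V$.

If $\mathcal L\dot P=0$, then $\dot v$ is high. Conversely, expand a high section in homogeneous harmonic terms about a point of $V$. Each term has polynomial coefficients $\Phi_{j\mu}$. The sum of the terms of degree less than $k$ is therefore $\dot v$ for some $\dot P$ with $\mathcal L\dot P=0$.

\begin{lemma}\label{lem:ansatz}
Let $x$ be compatible, and let $P,P'$ be admissible on $B=B_r(x)$. Then
\begin{gather}
C^{-1}\sup_Bd(v_P,v_{P'})\le|P-P'|_B\le C\big(\df(P,B)+\df(P',B)\big),\label{eq:inj}\\
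\sup_{B_{r/2}(x)}d(u,v_P)\le C\fint_Bd(u,v_P)+C\|\cQ^B(P)\|_{C^0}.\label{eq:sup}
\end{gather}
A minimizer $P$ for $\delta(x,r)$ satisfies
\begin{equation}\label{eq:close}
\delta(x,r)+|P-P_x|_B\le Cr^{\kappa+\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
For the first inequality in \eqref{eq:inj}, differentiate along the segment from $P$ to $P'$. For the second, choose a small ball on which $\arg\ell^0$ is close to $\theta_0$. There $d(v_P,v_{P'})=|\hat v_P-\hat v_{P'}|$. On the convex admissible set, the derivative of $P\mapsto(\hat v_P,\cQ)$ is close to \eqref{eq:lin}. So it suffices to show that \eqref{eq:lin} is injective.

Suppose that $\mathcal L\dot P=0$ and $\dot v=0$. The complex terms in $\dot v$ have only positive frequencies, and for fixed $j$ the numbers $\lambda$ are distinct modulo $1$. Hence $\kappa\dot\zeta a_1+z\dot A_{1\kappa}=0$, and the other $\dot A_{j\lambda}$ vanish. Applying $e$ gives $\dot\zeta=0$, and then $\dot A_{1\kappa}=0$.

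For \eqref{eq:sup}, rescale to $B_1$. Off $\cS(u)\cup\{\zeta=0\}$, both maps lie locally in charts. The distance between points of two charts is jointly convex and $1$-Lipschitz in each variable. So \eqref{eq:lap} gives
\[
\Delta d(u,v_P)\ge-|\Delta\hat v_P|\ge-C|\zeta|^{\kappa-2}\|\cQ^B(P)\|_{C^0}.
\]
This extends across the removed set, which is closed and $\cH^{n-1}$-null. Since $\Delta|\zeta|^\kappa\ge c|\zeta|^{\kappa-2}$, the function $d(u,v_P)+C\|\cQ^B(P)\|_{C^0}|\zeta|^\kappa$ is subharmonic. This gives \eqref{eq:sup}.

Finally $\df(P_x,B)\le Cr^{\kappa+\alpha}$ by \eqref{eq:rate}, and \eqref{eq:close} follows from \eqref{eq:inj}.
\end{proof}

\subsection{Blow-ups}

\begin{definition}
Let $x$ be compatible, $p\in\mathbb N$ and $\varepsilon>0$. The pair $(x,r)$ is \emph{$(p,\varepsilon)$-good} if $r\le\varepsilon$ and some minimizer for $\delta(x,r)$ satisfies
\[
\|A_j^B-b_ja_j\|\le\varepsilon b_j,\qquad b_{j+1}\le\varepsilon b_j,\qquad\delta(x,r)\le\varepsilon b_m .
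\]
Here $b_1=r^\kappa$, the $b_j$ are positive, and the $a_j$ are constant vectors with $|a_j-a_j^0|\le\eta_M-1/p$. An \emph{$M$-sequence} at $x$ is a sequence $r_i$ such that $(x,r_i)$ is $(p,\varepsilon_i)$-good, with $p$ fixed and $\varepsilon_i\to0$. We pass to a subsequence so that the vectors $a_j$ converge.
\end{definition}

We say that $M^+$ \emph{extends} $M$ if it is related to $M$ as in Lemma \ref{lem:extend}, has the same $e$, and has admissibility conditions that imply those of $M$. For a vector $a$ in the last slot of $M^+$, write $\psi_a=\re(az^{\kappa_{m+1}})$, regarded as a section of $\mathcal Y$.

\begin{lemma}\label{lem:blowup}
Let $r_i$ be an $M$-sequence at $x$, and let $\delta_i=\delta(x,r_i)$. After passing to a subsequence, there is a harmonic section $\bJ$ of $\mathcal V\times\mathcal Y$ on $B_{3/4}\setminus V$, called a \emph{blow-up}, with the following properties. We have $|\bJ|\le C$, and the $\mathcal V$-component of $\bJ$ is low. Let $t\le1/32$, and let $x_i$ be compatible points with $(x_i-x)/r_i\to\xi\in V\cap B_{1/2}$. Then:
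\begin{enumerate}
\item The pairs $(x_i,tr_i)$ are $(p,o(1))$-good.
\item Every limit point of $\delta(x_i,tr_i)/\delta_i$ lies between $C^{-1}\|\bJ\|_{\xi,t/2}$ and $C\|\bJ\|_{\xi,4t}+Ct^k$.
\item Let $M^+$ extend $M$ and let $\gamma>0$. Suppose that $\ell_x$, the limits of the $a_j$, and a vector $a$ lie in the interior of the admissible ranges of $M^+$. Then there are ans\"atze $P_i^+$ for $M^+$, whose last level is asymptotic to $\gamma\delta_i\psi_a((\cdot-x)/r_i)$, such that
\[
\limsup\delta_i^{-1}\df(P_i^+,B_{tr_i}(x))\le C\big\|d(\bJ,(0,\gamma\psi_a))\big\|_{0,4t}+Ct^k .
\]
\end{enumerate}
The constant $C$ does not depend on the sequence.
\end{lemma}

\begin{proof}
Rescale the domain by $r_i$. Let $P_i$ be the minimizers, and write $v_i=v_{P_i}$. Let $\Sigma$ be the set where $\re(\chi(a_j)z^{\kappa_j})=0$ for some root $\chi$ of some level $j$. It is a finite union of half-hyperplanes.

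Take a small ball $B'$ away from $V$ on which $v_i=\iota_l\circ\hat v_i$. Off any neighborhood of $\Sigma$, we have $|\chi(\hat v_i)|\ge cb_m\gg\delta_i$ for the roots $\chi$ not vanishing on $L$. So $u$ takes values in $\Pi_l$ there, by \eqref{eq:star}. Let $(F_i,J_i):B'\to L\times Y_l$ be the harmonic map whose boundary values are the projection of $u$ to $\Pi_l$. Its distance from $u$ is subharmonic. On $\partial B'$ this distance is at most $\delta_i$, and it vanishes off a shrinking neighborhood of $\Sigma$. Hence it is $o(\delta_i)$ locally uniformly in $B'$.

It follows that $|F_i-\hat v_i|$ and $|J_i|$ are at most $2\delta_i$. Also $\Delta\hat v_i=o(\delta_i)$, because of the weight $r^{-\alpha/2}$ in the defect. So along a subsequence
\[
\delta_i^{-1}(F_i-\hat v_i,J_i)\to(F,J).
\]
These local limits form a bounded harmonic section of $\mathcal V\times\mathcal Y$. We put $\bJ=(F^{\rm low},J)$.

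Suppose that $(P_i'-P_i)/\delta_i\to\dot P$ in the norm $|\cdot|_B$. Then
\begin{equation}\label{eq:conv}
\delta_i^{-1}d(u,v_{P_i'})\to\big(|F-\dot v|^2+|J|^2\big)^{1/2}
\end{equation}
locally uniformly off $V$. The convergence is bounded by \eqref{eq:inj}, so it also holds in $L^1$. By \eqref{eq:close},
\begin{equation}\label{eq:Qlin}
\cQ^B(P_i')=\cQ^B(P_i)+\mathcal L(P_i'-P_i)+O(r_i^\alpha\delta_i)\qquad\text{in }C^k .
\end{equation}

The ansatz $P_i$ is admissible on $B_{tr_i}(x_i)$, with amplitudes $t^{\kappa_j}b_j$, and its defect there is at most $C(t)\delta_i$. By \eqref{eq:inj}, the minimizer $P_i'$ on that ball is within $C(t)\delta_i$ of $P_i$. This gives (1). Along a subsequence $(P_i'-P_i)/\delta_i\to\dot P$. Both residuals are $o(\delta_i)$, so $\mathcal L\dot P=0$ by \eqref{eq:Qlin}. Hence $\dot v$ is high. The lower bound in (2) now follows from \eqref{eq:conv} and orthogonality.

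For the upper bound, choose $\dot P$ with $\mathcal L\dot P=0$ such that $\dot v$ is the expansion of $F^{\rm high}$ at $\xi$ in degrees less than $k$. Then $\|F^{\rm high}-\dot v\|_{\xi,4t}\le Ct^k$. Let $T_i$ be the Taylor polynomial of degree $k-1$ of $\cQ^B(P_i)$ at $(x_i-x)/r_i$. Since $\mathcal L$ is onto, there is $\Pi_i=o(\delta_i)$ with $\mathcal L\Pi_i=-T_i$. Put $P_i'=P_i+\delta_i\dot P+\Pi_i$. By \eqref{eq:Qlin}, its weighted residual on $B_{tr_i}(x_i)$ is at most
\[
C(tr_i)^{-\alpha/2}\big(t^{k+1}r_i^{\alpha/2}+r_i^\alpha\big)\delta_i\le\big(Ct^k+o(1)\big)\delta_i .
\]
Also $(tr_i)^k\le t^k\delta_i$. We bound $\sup d(u,v_{P_i'})$ by \eqref{eq:sup} and \eqref{eq:conv}. This proves (2).

For (3), add to $P_i'$ a last level whose rescaled coefficient is the constant $\gamma\delta_ia$. Its residual is $O(r_i^\alpha\delta_i)$. In \eqref{eq:conv}, $|J|$ is replaced by $d(J,\gamma\psi_a)$. The rest of the argument is unchanged.
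\end{proof}

The proof also shows that blow-ups at comparable scales agree, up to rescaling and a constant factor. Indeed, passing from one minimizer to another changes $F$ by a high section.

\section{Proof of Theorem \ref{thm:locB}}\label{sec:proofB}

The conditions on $\theta_l$, $a_j^0$ and $\ell^0$ are open. We therefore choose these data, and $e$ and $\eta_M$, from fixed countable dense sets. Only countably many models then occur. If there is an $M$-sequence at $x$, define
\[
\sigma_M(x)=\min\big\{k-1,\ \inf\ord_0\bJ\big\},
\]
where the infimum is over all blow-ups along all $M$-sequences at $x$.

\begin{lemma}\label{lem:density}
\leavevmode
\begin{enumerate}
\item Let $s<\sigma_M(x)$. There is a dyadic $\vartheta\in(0,1)$ such that for each $p$ there is $\varepsilon>0$ with
\begin{equation}\label{eq:decay}
\delta(x,\vartheta r)\le\vartheta^s\delta(x,r)\quad\text{whenever $(x,r)$ is $(p,\varepsilon)$-good.}
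\end{equation}
\item For $\cH^{n-2}$-almost every $x\in G$ the following holds for all $k$ and $M$. Every blow-up at $x$ satisfies $\ord_\xi\bJ\ge\sigma_M(x)$ for all $\xi\in V\cap B_{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sections}(2), every blow-up satisfies $\|\bJ\|_{0,t}\le Ct^{\sigma_M(x)}$. If \eqref{eq:decay} failed for every $\varepsilon$, Lemma \ref{lem:blowup}(2) would give $\vartheta^s\le C\vartheta^{\sigma_M(x)}$. This is false for small $\vartheta$, which proves (1).

For each $k$, $M$, $p$ and rational $s,\vartheta,\varepsilon$, consider the set of compatible points at which \eqref{eq:decay} holds. These are countably many subsets of a $C^1$ manifold. Almost every $x\in G$ is a point of outer density one for each of these sets that contains it.

Fix such an $x$, a blow-up $\bJ$, a rational $s<\sigma_M(x)$, and $\xi\in V\cap B_{1/2}$. The manifold is tangent to $V$ at $x$. So there are points $x_i$ satisfying \eqref{eq:decay} with the same parameters as $x$, such that $(x_i-x)/r_i\to\xi$. By Lemma \ref{lem:blowup}(1), for each $l$ and all large $i$,
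\[
\delta(x_i,\vartheta^lr_i/32)\le\vartheta^{sl}\delta(x_i,r_i/32)\le C\vartheta^{sl}\delta_i .
\]
The lower bound in Lemma \ref{lem:blowup}(2) gives $\ord_\xi\bJ\ge s$.
\end{proof}

From now on $x$ is a point as in Lemma \ref{lem:density}(2). Given a good pair $(x,r)$ with amplitudes $b_j$, put
\[
b_j^l=2^{-l\kappa_j}b_j,\qquad\omega_l=\frac{\delta(x,2^{-l}r)}{b_m^l},\qquad S_l=\omega_0+\dots+\omega_l .
\]

\begin{lemma}\label{lem:propagate}
Let $(x,r)$ be $(p,\varepsilon)$-good. Suppose that $\varepsilon$ and $S_l$ are small in terms of $p$, and that $r$ is small in terms of $x$. Then $\omega_{l+1}\le C\omega_l$, and $(x,2^{-l}r)$ is $(p,C(\varepsilon+S_l))$-good, with amplitudes $b_j^l$ and the same vectors $a_j$.
\end{lemma}

\begin{proof}
We argue by induction on $l$. The minimizer at step $l'$ is admissible at step $l'+1$; for $\zeta$ this follows from \eqref{eq:close}. Hence $\omega_{l'+1}\le C\omega_{l'}$. By \eqref{eq:inj}, the two minimizers differ by at most $C\delta(x,2^{-l'}r)$. On the ball of step $l$, the level $j$ part of this difference has norm at most
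\[
C2^{-(l-l')\kappa_j}\delta(x,2^{-l'}r)\le C\omega_{l'}b_j^l .
\]
Now sum over $l'$.
\end{proof}

The next lemma is the main step. It says that the defect cannot grow relative to the last level of the model.

\begin{lemma}\label{lem:nogrowth}
Suppose that there is an $M$-sequence at $x$, and that $\kappa_m<k-2$. If $m\ge2$, suppose also that $M$ extends a model $M^-$ with $\sigma_{M^-}(x)=\kappa_m$. Then $\sigma_M(x)\ge\kappa_m$.
\end{lemma}

\begin{proof}
Suppose that $\sigma:=\sigma_M(x)<\kappa_m$. Choose $s$ with $\sigma<s<\min(\kappa_m,\sigma+\eta_\sigma)$. There is an $M$-sequence $r_i$, with some parameter $p$, whose blow-up has order less than $s$ at $0$. For a starting radius $r$, put $\varphi_l=2^{sl}\delta(x,2^{-l}r)$.

\emph{Step 1: growth persists.} We claim that there are $K$ and $\varepsilon_0$ with the following property. If $(x,r)$ is $(p,\varepsilon_0)$-good and $\varphi_K=\max_{l\le K}\varphi_l$, then $\varphi_l>\varphi_K$ for some $l\in(K,2K]$.

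If not, then for each $K$ there is an $M$-sequence along which $\varphi_K=\max_{l\le2K}\varphi_l$. Let $\bJ$ be its blow-up, and let $\Phi=\lim\varphi_K/\varphi_0\ge1$. By Lemma \ref{lem:blowup}(2), for large $K$,
\[
\|\bJ\|_{0,2^{-l-1}}\le C2^{-sl}\Phi\quad(5\le l\le2K),\qquad\|\bJ\|_{0,2^{2-K}}\ge c\,2^{-sK}\Phi .
\]
Rescale by $2^{-K}$, normalize, and let $K\to\infty$. We obtain a nonzero section on $\R^n\setminus V$ with $\|\cdot\|_{0,t}\le Ct^s$ for all $t>0$. By convexity it is homogeneous of degree $s$. By Lemma \ref{lem:density}(2) and convexity, it has order at least $\sigma$ along $V$. This contradicts Lemma \ref{lem:gap}, and the claim follows.

\emph{Step 2: the defect becomes comparable to the last level.} Start at $r=r_i$, with $i$ large. Call $l$ a \emph{record} if $\varphi_l=\max_{l'\le l}\varphi_{l'}$. The blow-up has order less than $s$, so there is a record $l>K$ that is bounded independently of $i$. At this record $\omega_l\to0$ as $i\to\infty$.

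Put $c=\kappa_m-s>0$. At any record $l$,
\begin{equation}\label{eq:back}
\omega_{l'}\le2^{-c(l-l')}\omega_l\qquad(l'\le l).
\end{equation}
Fix a small $\varepsilon_*>0$. Suppose that $l>K$ is a record with $\omega_l<\varepsilon_*$. By \eqref{eq:back} and Lemma \ref{lem:propagate}, the pair $(x,2^{K-l}r_i)$ is $(p,\varepsilon_0)$-good. So Step 1 gives another record within $K$ steps. At records, $\omega_l\ge2^{cl}\omega_0$. Hence there is a first record $l_i>K$ with $\omega_{l_i}\ge\varepsilon_*$. It satisfies $\omega_{l_i}\le C^K\varepsilon_*$, and $l_i\to\infty$. Put $\rho_i=2^{-l_i}r_i$ and $\beta_i=b_m^{l_i}$, so that
\begin{equation}\label{eq:exit}
\delta_M(x,\rho_i)\ge\varepsilon_*\beta_i .
\end{equation}
If $m=1$, then $\beta_i=\rho_i^\kappa$, and \eqref{eq:exit} contradicts \eqref{eq:close}. So let $m\ge2$.

\emph{Step 3: comparison with $M^-$.} Fix $R=2^l$, and delete the last level from the minimizer on $B_{R\rho_i}(x)$. This gives an ansatz for $M^-$ with defect at most $CR^{\kappa_m}\beta_i$. We have $b_m/b_{m-1}\to0$. So in the proof of Lemma \ref{lem:propagate}, the relative changes of the levels $j<m$ tend to $0$. By \eqref{eq:inj}, the radii $R\rho_i$ form an $M^-$-sequence.

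Normalize the corresponding blow-ups by $\beta_i$, and rescale them by $\rho_i$. Along a diagonal subsequence they fit together into one section $\bJ=(F,J)$ on $\R^n\setminus V$. It satisfies $\|\bJ\|_{0,R}\le CR^{\kappa_m}$. By Lemma \ref{lem:density}(2) for $M^-$, it has order at least $\kappa_m$ along $V$. So $\bJ$ is a cylinder of degree $\kappa_m$, by Lemma \ref{lem:sections}(3). A cylinder of this degree in $\mathcal V$ is high for $M^-$, and so $F=0$.

By \eqref{eq:back} and Lemma \ref{lem:propagate}, we have $\|d(J,\psi_{a_m})\|_{0,R}\le CR^{\kappa_m-c}$ for large $R$. Here $a_m$ is the limit of the last vectors along the sequence $r_i$. By homogeneity $J=\psi_{a_m}$.

Now apply Lemma \ref{lem:blowup}(3) to the $M^-$-sequence $R\rho_i$, with $t=1/R$. It gives
\[
\limsup\delta_M(x,\rho_i)/\beta_i\le CR^{\kappa_m-k}.
\]
For large $R$ this contradicts \eqref{eq:exit}.
\end{proof}

\begin{proposition}\label{prop:flat}
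There are $s>\max(\kappa,k-3)$ and a model $M$ compatible with $x$ such that $\delta_M(x,2^{-l}r)\le C2^{-ls}$ for some $r>0$ and all $l$.
\end{proposition}

\begin{proof}
Start with a model of depth one given by $u_x$. By \eqref{eq:close}, every sequence $r_i\to0$ is an $M$-sequence. Suppose now that $M$ satisfies the hypotheses of Lemma \ref{lem:nogrowth}, so that $\sigma:=\sigma_M(x)\ge\kappa_m$.

Suppose first that $\sigma<k-2$. Choose a blow-up $\bJ$ with $\ord_0\bJ<\min(\sigma+\eta_\sigma,k-1)$. Along some sequence $t\to0$, the sections $\bJ(t\,\cdot)/\|\bJ\|_{0,t}$ converge to a nonzero section that is homogeneous of degree $\ord_0\bJ$. By Lemma \ref{lem:density}(2), the limit has order at least $\sigma$ along $V$. By Lemma \ref{lem:gap}, it is a cylinder of degree $\sigma$. Its $\mathcal V$-component is low and $\sigma\ge\kappa_m$, so that component vanishes.

Lemma \ref{lem:extend} now gives an extension $M^+$ with $\kappa_{m+1}=\sigma$. We center its admissible ranges near $\ell_x$, the limits of the $a_j$, and the vector of the new cylinder. Apply Lemma \ref{lem:blowup}(3) with $\gamma=t^{-\sigma}\|\bJ\|_{0,t}$. On $B_{tr_i}(x)$, the new level has amplitude comparable to $\|\bJ\|_{0,t}\delta_i$. As $t\to0$, the defect becomes negligible compared with this, because $t^k=o(\|\bJ\|_{0,t})$. For fixed $t$, the ratio of the new amplitude to the previous one tends to $0$ as $i\to\infty$. By \eqref{eq:inj}, a diagonal sequence of the radii $tr_i$ is an $M^+$-sequence. Thus $M^+$ satisfies the hypotheses of Lemma \ref{lem:nogrowth}.

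The dimension of $L$ increases at each step. So after at most $N$ steps we have $\sigma_M(x)\ge k-2>\kappa_m$. Choose $s$ with $\max(\kappa_m,k-3)<s<k-2$, and start at a sufficiently late term $r$ of an $M$-sequence. As long as the pairs $(x,2^{-l}r)$ stay good, \eqref{eq:decay} makes $\omega_l$ decay geometrically. Then $S_l\le C\omega_0$, and the pairs stay good by Lemma \ref{lem:propagate}. Hence \eqref{eq:decay} applies for all $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:locB}]
Let $x$, $s$, $M$ and $r$ be as in Proposition \ref{prop:flat}. Decreasing $s$ slightly, we may assume that $s-\kappa$ is not an integer. Let $\zeta_l$ be the first polynomial of the minimizer at radius $\rho_l=2^{-l}r$. By \eqref{eq:inj}, $|\zeta_{l+1}-\zeta_l|\le C\rho_l^{1+s-\kappa}$ on $B_{\rho_l}(x)$. Summing the Taylor coefficients at $x$ gives a polynomial $\zeta_\infty$ with
\[
\zeta_\infty(x)=0,\qquad d\zeta_\infty(x)=\ell_x,\qquad\sup_{B_{\rho_l}(x)}|\zeta_l-\zeta_\infty|\le C\rho_l^{1+s-\kappa}.
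\]

Let $x'\in G\cap B_{\rho_l/2}(x)$, and put $\lambda=|\zeta_l(x')|$. For small $c>0$, consider the ball $B_{c\lambda}(x')$. On it $|u|\le C(c\lambda)^\kappa$, by Theorem \ref{thm:locA}(1). By \eqref{eq:close}, the minimizer satisfies $\hat v_P=\re(a_1\zeta_l^\kappa)+O(\rho_l^\alpha|\zeta_l|^\kappa)$. So the supremum of $|v_P|$ on this ball is at least $C^{-1}c\lambda^\kappa$ for large $l$. Since $\kappa>1$, we may fix $c$ so small that these two bounds give $\lambda^\kappa\le C\delta_M(x,\rho_l)$. As $s/\kappa\le1+s-\kappa$, we conclude that
\[
|\zeta_\infty(x')|\le C|x'-x|^{s/\kappa}\qquad\text{for }x'\in G\text{ near }x .
\]
Thus $G$ has contact of order $(k-3)/\kappa$ at $x$ with the smooth manifold $\{\zeta_\infty=0\}$. This holds for every large $k$, at almost every $x\in G$.

Locally $G$ is the graph of a $C^1$ function $\gamma$ over a set $G_0\subset\R^{n-2}$, which we may take to be compact. For almost every $y\in G_0$ and every $l$, we have found a polynomial $T_{y,l}$ of degree at most $l$ such that
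\[
|\gamma(y')-T_{y,l}(y')|\le C|y'-y|^{l+1}\qquad(y'\in G_0).
\]
The set of $y$ where this holds, with $C$ and the coefficients at most a given number, is closed. Discard a set of arbitrarily small measure. We may then assume that these bounds are uniform for each $l$, and that $G_0$ fills at least half of every sufficiently small ball centered at a remaining point.

A polynomial of degree at most $l$ that is $O(\rho^{l+1})$ on half of a ball of radius $\rho$ is $O(\rho^{l+1})$ on any comparable ball. Hence $T_{y,l}$ is the truncation of $T_{y,l+1}$, and these polynomials satisfy Whitney's compatibility conditions to all orders. By \cite{Whi}, $\gamma$ agrees on the remaining set with a $C^\infty$ function. Letting the discarded measure tend to zero completes the proof.
\end{proof}

\begin{thebibliography}{BDM}
\bibitem[Alp]{Alp} O. Alper, \emph{On the singular set of free interface in an optimal partition problem}, Comm. Pure Appl. Math. 73 (2020).
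\bibitem[BD25]{BD25} C. Breiner and B. K. Dees, \emph{Rectifiability of the singular strata for harmonic maps to Euclidean buildings}, arXiv:2502.14049.
\bibitem[BD26]{BD26} C. Breiner and B. K. Dees, \emph{On the possible orders of harmonic maps into Euclidean buildings}, arXiv:2604.16608.
\bibitem[BDM]{BDM} C. Breiner, B. K. Dees and C. Mese, \emph{Harmonic maps into Euclidean buildings and non-Archimedean superrigidity}, arXiv:2408.02783.
\bibitem[CN]{CN} J. Cheeger and A. Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. 66 (2013).
\bibitem[De]{Dees} B. K. Dees, \emph{Rectifiability of the singular set of harmonic maps into buildings}, arXiv:2106.06670.
\bibitem[DS]{DS} C. De Lellis and E. Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. 211 (2011).
\bibitem[FS]{FS} A. Figalli and J. Serra, \emph{On the fine structure of the free boundary for the classical obstacle problem}, Invent. Math. 215 (2019).
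\bibitem[FZ]{FZ} F. Franceschini and W. Zato\'n, \emph{$C^\infty$ partial regularity of the singular set in the obstacle problem}, Anal. PDE 18 (2025).
\bibitem[GS]{GS} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).
\bibitem[KL]{KL} B. Kleiner and B. Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997).
\bibitem[KS]{KS} N. Korevaar and R. Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993).
\bibitem[Kr]{Kru} B. Krummel, \emph{Constant frequency and the higher regularity of branch sets}, arXiv:1410.7339.
\bibitem[KW]{KW} B. Krummel and N. Wickramasekera, \emph{Fine properties of branch point singularities: Dirichlet energy minimizing multi-valued functions}, arXiv:1711.06222.
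\bibitem[NV]{NV} A. Naber and D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017).
\bibitem[OV]{OV} R. Ognibene and B. Velichkov, \emph{Structure of the free interfaces near triple junction singularities in harmonic maps and optimal partition problems}, arXiv:2412.00781.
\bibitem[Si]{Sim} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).
\bibitem[SW]{SW} L. Simon and N. Wickramasekera, \emph{A frequency function and singular set bounds for branched minimal immersions}, Comm. Pure Appl. Math. 69 (2016).
\bibitem[St]{Sta} S. Stanbury, \emph{Regularity of $Q$-valued $C^1$ harmonic functions with applications to stable minimal hypersurfaces}, arXiv:2611.14409.
\bibitem[SS]{SS} I. Stoner and Y. Sun, \emph{Rectifiability of the singular strata for harmonic maps to DM-complexes}, arXiv:2609.00183.
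\bibitem[Su]{Sun} X. Sun, \emph{Regularity of harmonic maps to trees}, Amer. J. Math. 125 (2003).
\bibitem[Wh]{Whi} H. Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. 36 (1934).
\end{thebibliography}

\end{document}
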